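\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccot}{arccot}
\numberwithin{equation}{section}

\title[Threshold blow-up for wave maps]{Uniqueness of threshold blow-up for co-rotational wave maps}
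\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study co-rotational wave maps from $\RR^{1+2}$ to the two-sphere. Topologically trivial solutions with energy less than $8\pi$ scatter, and Rodriguez has shown that finite time blow-up occurs at the energy $8\pi$. We prove that this minimal blow-up solution is unique up to symmetries, which completes the classification at the threshold. Uniqueness at the threshold was known in equivariance classes $k\geq 4$, where the solutions are global. More generally, we show that a smooth wave map which is not flat at the origin is the radiation of exactly one solution concentrating a single bubble. Uniqueness holds in the energy space, with no assumption on the blow-up rate.
\end{abstract}

\maketitle

\section{Introduction and main results}

A co-rotational wave map from $\RR^{1+2}$ to $\mathbb{S}^2$ is described by its polar angle $u(t,r)$, which solves
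\begin{equation}
\label{WM}
u_{tt}-u_{rr}-\frac1r u_r+\frac{\sin 2u}{2r^2}=0,\qquad r>0.
\end{equation}
The Cauchy problem is locally well-posed for data of finite energy \cite{STZ,SS}. Setting
$$E(u;R)=\pi\int_0^R\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr,$$
the energy $E(u)=E(u;\infty)$ is conserved, and it is invariant under the scaling $u(t/\mu,r/\mu)$.

The harmonic map $Q(r)=2\arctan r$ and its rescalings $Q_\mu(r)=Q(r/\mu)$ are stationary solutions of energy $4\pi$. They minimize the energy in their homotopy class, by the Bogomol'nyi identity: if $u(t,0)=0$,
\begin{equation}
\label{Bogo}
E(u;R)=\pi\int_0^R\Big(u_t^2+\Big(u_r-\frac{\sin u}{r}\Big)^2\Big)r\,dr+2\pi\big(1-\cos u(t,R)\big).
\end{equation}

Singularities of \eqref{WM} form by concentration of $Q$ \cite{Struwe}. Examples were given in \cite{KST,RR}, and the soliton resolution was proved in \cite{DKMM,JL3}. For solutions of degree zero, that is $u(t,0)=u(t,\infty)=0$, the threshold is $2E(Q)=8\pi$.
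\begin{itemize}
\item If $E(u)<8\pi$, then $u$ is global and scatters \cite{CKLS}.
\item If $E(u)=8\pi$, then $u$ scatters in at least one time direction. In the other one it either scatters or blows up in finite time, and blow-up does occur. These results are due to Rodriguez \cite{Rod}.
\end{itemize}
In equivariance classes $k\geq2$ the threshold solutions are global \cite{JL1}. For $k\geq 4$, Jendrej and Lawrie \cite{JL2} proved that only one of them, up to symmetries, fails to scatter. For \eqref{WM}, which is the case $k=1$, uniqueness was left open.

A related question concerns the radiation, that is the regular part of a blow-up solution. Jendrej, Lawrie and Rodriguez \cite{JLR} constructed solutions of \eqref{WM} whose radiation behaves like $r^\nu$, $\nu>9/2$, at the blow-up time, and proved that this radiation determines the blow-up rate. Whether it determines the solution was also left open. We answer the first question, and the second one for smooth radiation.

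We place the singularity at $t=0$ and work with small $t>0$. Let $\nu\geq1$ be an integer. A \emph{radiation of order $\nu$} is a finite energy solution $u^*$, defined near $t=0$, such that $(u^*-\pi)/r$ is a smooth function of $(t,x)\in\RR^{1+2}$, $r=|x|$, near the origin, and vanishes there exactly to the order $\nu-1$. In this case (see \S\ref{sub.cauchy})
\begin{equation}
\label{defa}
a(t):=-\tfrac12\partial_ru^*(t,0)=a_0t^{\nu-1}+O(t^\nu),\qquad a_0\neq0.
\end{equation}
A \emph{one-bubble solution with radiation $u^*$} is a finite energy solution $u$, defined on some interval $(0,T]$, such that
\begin{equation}
\label{onebubble}
u(t,0)=0,\qquad u(t,r)=u^*(t,r)\text{ for }r\geq t,\qquad \lim_{t\to0}E(u(t);t)=4\pi.
\end{equation}
Two solutions that agree for small $t$ are identified. Let
\begin{equation}
\label{deflambda}
\ell=|\log t|,\qquad \lambda(t)=\frac{2a_0}{\nu^2(\nu+1)}\,\frac{t^{\nu+1}}{\ell}.
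\end{equation}

\begin{theo}[Special solutions]
\label{th.exist}
Let $u^*$ be a radiation of order $\nu$ with $a_0>0$. There exists a one-bubble solution $U$ with radiation $u^*$ such that, as $t\to0$,
$$\partial_rU(t,0)=\frac{2}{\lambda(t)}\Big(1+O\Big(\frac{\log\ell}{\sqrt\ell}\Big)\Big).$$
\end{theo}

\begin{theo}[The radiation determines the solution]
\label{th.unique}
Let $u^*$ be a radiation of order $\nu$. If $a_0>0$, then $U$ is the only one-bubble solution with radiation $u^*$. If $a_0<0$, there is none.
\end{theo}

\begin{remark}
The symmetry $u\mapsto2\pi-u$ changes the sign of $a_0$ and the orientation of the bubble. If both orientations are allowed, each radiation of finite order thus gives exactly one solution. In higher equivariance classes, smoothness of the radiation is on the contrary an obstruction to blow-up, see \cite{JYZ}.
\end{remark}

\begin{remark}
When $\nu\geq5$ and the data of $u^*$ belong to the class of \cite{JLR}, the existence of a solution and the rate \eqref{deflambda} are contained in that work. Uniqueness is new for every $\nu$. We do not treat the non-integer exponents of \cite{JLR}, or radiations vanishing to infinite order.
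\end{remark}

The stationary solution $\pi-Q$ is a radiation of order $1$ with $a_0=1$. Denote by $U_{\min}$ the corresponding maximal solution. It has degree zero and energy $8\pi$, and it concentrates at the scale $t^2/|\log t|$.

\begin{theo}[Classification at the threshold energy]
\label{th.classif}
Let $u$ be a solution of \eqref{WM} of degree zero with $E(u)=8\pi$. Then either $u$ is global and scatters in both time directions, or there exist $t_0\in\RR$, $\mu_0>0$ and $\iota,\iota'\in\{-1,+1\}$ such that
$$u(t,r)=\iota\,U_{\min}\Big(\frac{\iota'(t-t_0)}{\mu_0},\frac{r}{\mu_0}\Big).$$
\end{theo}

\begin{remark}
In particular, the solution constructed in \cite{Rod} is $U_{\min}$ up to symmetries. We do not address the classes $k=2,3$.
\end{remark}

We follow the strategy introduced by Duyckaerts and Merle \cite{DM} for the energy-critical wave equation. A virial identity bounds the time integral of the distance to the ground state by its value at an endpoint, and with modulation theory this gives the asymptotics of an arbitrary solution. A special solution is then built near an approximate one. Finally, the two are identified by an estimate integrated from the singular time.

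In \cite{DM} the scale converges and the errors are exponentially small. Here the scale tends to $0$, the linearized energy may grow like a power of $t$, and a solution in the energy space is too rough to linearize around. As in \cite{JL2}, we therefore compare the unknown solution to a regular one. The new ingredient is a version of the Bogomol'nyi energy \emph{relative to $U$}. Its density comes from an exact first-order system, whose growth exponent can be made arbitrarily small. The factorization behind \eqref{Bogo} has been used in the study of blow-up in \cite{RoSt,RR,BKT}. The correction of an energy by a localized virial term comes from \cite{RaSz,J}, and the unknown $r\cot(u/2)$ appears in the numerical work \cite{LS}.

Section \ref{sec.prelim} contains the energy estimate for the first-order system. In Section \ref{sec.scale} we find the scale of any one-bubble solution. Section \ref{sec.constr} gives uniform bounds near an approximate solution, and the theorems are proved in Section \ref{sec.proofs}. Two elementary computations are left to the appendices.

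\section{Preliminaries}
\label{sec.prelim}

Throughout the paper $t>0$ is small, pointwise estimates are understood in the cone $r\leq t$, and $o(1)$ is uniform in $r$ as $t\to0$. We denote by $\|\cdot\|$ the norm of $L^2((0,t),r\,dr)$, and we write
$$\|(w,w_t)\|_{\HHH}^2=\int_0^\infty\Big(w_t^2+w_r^2+\frac{w^2}{r^2}\Big)r\,dr,\qquad \theta(y)=\frac{y}{1+y^2}.$$
We fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The Cauchy problem and the radiation}
\label{sub.cauchy}
Solutions are those given by the local theory \cite{STZ,SS}. They are continuous in the energy space, determined by their data at one time, and propagate at finite speed. If $u(t,0)=0$, then near the axis $\tilde u=u/r$ solves a radial wave equation on $\RR^{1+4}$, with a right-hand side $O(|\tilde u|^3)$ that lies in $L^1_{\rm loc}L^2$. For a compact time interval $J$, the local energy estimate (see e.g.\ \cite{Ste}) bounds the quantity below uniformly in $\eps$. By density of smooth functions,
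\begin{equation}
\label{axis}
\lim_{\eps\to0}\frac1\eps\int_J\int_0^\eps\Big(u_t^2+u_r^2+\frac{u^2}{r^2}\Big)r\,dr\,dt=0.
\end{equation}

Let $u^*=\pi+b$ be a radiation of order $\nu$. The first nonzero Taylor polynomial of $b/r$ is a radial solution of the free wave equation on $\RR^{1+4}$, so it cannot vanish identically on the axis. This gives \eqref{defa}, and
\begin{equation}
\label{devb}
b=-2r\,a(t)+O(r^3t^{\nu-3}),\qquad f^*:=r\cot(u^*/2)=r^2a(t)+O(r^4t^{\nu-3}).
\end{equation}
The fields $t\partial_t$ and $r\partial_r$ may be applied to these expansions any number of times.

\subsection{A first-order system}
We will meet several pairs $\Psi=(\phi,\psi)$ that vanish for $r>t$ and satisfy, in the sense of distributions on $\{r>0\}$,
\begin{equation}
\label{Dirac}
\phi_t=\psi_r+\frac{1+c}{r}\psi+\beta\phi+F_1,\qquad \psi_t=\phi_r-\frac cr\phi-\beta\psi+F_2.
\end{equation}
On compact time intervals, $c$, $\beta$, $\|\Psi\|$ and $\|F\|$ will be bounded, where $F=(F_1,F_2)$. Moreover \eqref{axis} will hold with $|\Psi|^2$ as the integrand. Then
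\begin{equation}
\label{idE}
\frac12\frac{d}{dt}\|\Psi\|^2=\int\big(\beta(\phi^2-\psi^2)+F\cdot\Psi\big)r\,dr,
\end{equation}
and, for a Lipschitz function $q(t,r)$,
\begin{multline}
\label{idV}
\frac{d}{dt}\int rq\,\phi\psi\,r\,dr=-\int\Big[\Big(\frac{rq_r}{2}+(1+c)q\Big)\phi^2+\Big(\frac{rq_r}{2}-cq\Big)\psi^2\Big]r\,dr\\
+\int\big(rq_t\,\phi\psi+rq(F_1\psi+F_2\phi)\big)r\,dr.
\end{multline}
Indeed, $\phi\pm\psi$ solve transport equations with locally square integrable sources, which justifies the computation away from $r=0$. A cut-off at the axis is removed with \eqref{axis}. The next claim, proved in Appendix \ref{app.weight}, provides the weight $q$.

\begin{claim}
\label{cl.weight}
Let $\gamma_0\in\{0,1\}$, $K\geq1$ and $\delta\in(0,1)$. There exist $\eps_0>0$ and a compactly supported Lipschitz function $q$ on $[0,\infty)$ with the following property. For almost every $y>0$, and all real $c,\gamma$ such that
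$$|c|\leq1+\eps_0,\qquad |c-\sgn(1-y)|+|\gamma-\gamma_0\mathbf{1}_{y<1}|\leq K\theta(y)+\eps_0,$$
we have
\begin{equation}
\label{weight}
\max\big\{\gamma-(1+c)q,\;cq-\gamma\big\}-\tfrac12yq'\leq\delta-\theta/\delta.
\end{equation}
\end{claim}

\begin{prop}[Energy estimate]
\label{pr.energy}
Assume $a_0>0$, and let $y=r/\lambda(t)$, $\theta=\theta(y)$. Let $\Psi$ be as above. Assume that for a locally Lipschitz function $\alpha(t)$, a constant $K$ and a function $\eps(t)\to0$,
\begin{equation}
\label{hyp.coef}
\begin{gathered}
K^{-1}\leq t\alpha\leq K,\qquad t\lambda|\alpha'|\leq\eps(t),\qquad |c|\leq1+\eps(t),\\
|c-\sgn(1-y)|+t\,|\beta-\alpha\mathbf{1}_{y<1}|\leq K\theta+\eps(t).
\end{gathered}
\end{equation}
Let $\delta\in(0,1)$. There is $t_\delta>0$, depending only on $\delta$, $K$ and $\eps(\cdot)$, and for $t\leq t_\delta$ a function $\FFF(t)$ with $\frac14\|\Psi\|^2\leq\FFF\leq\|\Psi\|^2$, such that for any splitting $F=F^\flat+F^\sharp$,
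\begin{equation}
\label{energy}
\FFF'\leq\frac\delta t\|\Psi\|^2+\delta t\,\|\theta^{-1/2}F^\flat\|^2+2\|F^\sharp\|\,\|\Psi\|.
\end{equation}
\end{prop}

\begin{proof}
Take $q$ from Claim \ref{cl.weight} with parameters $1$, $K^2$ and $\delta/(2K)$, and set
$$\FFF=\frac12\|\Psi\|^2+\alpha\int r\,q(r/\lambda)\,\phi\psi\,r\,dr.$$
The second term is $O(\lambda/t)\|\Psi\|^2$. When the time derivative falls on $\alpha$ or $\lambda$, we get $O(\lambda|\alpha'|+\lambda/t^2)\|\Psi\|^2=o(1/t)\|\Psi\|^2$. By \eqref{idE}, \eqref{idV}, and \eqref{weight} with $\gamma=\beta/\alpha$,
$$\FFF'\leq\frac\delta t\|\Psi\|^2-\frac{1}{\delta t}\|\theta^{1/2}\Psi\|^2+2\int|F||\Psi|\,r\,dr.$$
The Cauchy--Schwarz inequality gives \eqref{energy}.
\end{proof}

\section{The scale of a one-bubble solution}
\label{sec.scale}

In this section $u$ is an arbitrary one-bubble solution with radiation $u^*=\pi+b$, and $v=u-b$. Thus $v(t,0)=0$ and $v=\pi$ for $r\geq t$.

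\begin{prop}
\label{pr.scale}
We have $a_0>0$, and there is a function $\mu(t)$ such that $\mu/\lambda\to1$ and
$$\|v-Q_\mu\|_{L^\infty}+\|(v-Q_\mu,v_t)\|_{\HHH}\lesssim t^\nu.$$
\end{prop}

\subsection{Modulation}
Let $\phi=v_t$, $\psi=v_r-\frac{\sin v}{r}$ and $\dd(t)=\|(\phi,\psi)\|$. These functions solve \eqref{Dirac} with
$$c=\cos v,\quad\beta=0,\quad F_2=0,\quad F_1=\frac{\sin2b}{r^2}\sin^2v+\frac{\sin^2b}{r^2}\sin2v.$$
By \eqref{Bogo} and \eqref{onebubble}, $\dd\to0$. By \eqref{devb}, $\|F_1\|\lesssim t^{\nu-1}$, so \eqref{idE} gives
\begin{equation}
\label{dtnu}
\dd\lesssim t^\nu.
\end{equation}

Fix $t$ and a point $r_0$ where $v=\pi/2$. In the variable $x=\log(r/r_0)$ we have $v_x=\sin v+r\psi$, and $r\psi$ has norm at most $\dd$ in $L^2(dx)$. For the equation $v_x=\sin v$, the equilibrium $\pi$ is exponentially stable forward and the equilibrium $0$ is exponentially stable backward. Hence $v-Q_{r_0}=O(\dd)$ in $L^\infty\cap L^2(dx)$.

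Choose a smooth function $\Gamma$ such that $\Gamma'$ is supported in $[\pi/4,3\pi/4]$, $\Gamma(\pi)=0$ and $\int_0^\infty\Gamma(Q)dr=1$. Let $\mu(t)=\int_0^\infty\Gamma(v)dr$. Then $\mu=r_0(1+O(\dd))$, and $w=v-Q_\mu$ satisfies
\begin{equation}
\label{modul}
\|w\|_{L^\infty}+\|(w,v_t)\|_\HHH+|\mu'|\lesssim\dd,\qquad \mu\lesssim t\,\dd.
\end{equation}
The last bound is obtained by evaluating $w$ at $r=t$. In the rest of this section, $y=r/\mu$, $\theta=\theta(y)$ and $L=\log(t/\mu)$. Note that $\sin Q_\mu=2\theta$, $1-\cos Q_\mu=2y\theta$, and $\mu L\lesssim t^{\nu+1}\ell$.

\subsection{Virial estimate}
\begin{lemma}
\label{lem.virial}
We have $a_0>0$ and $\dd^2\lesssim t^{\nu-1}\mu$.
\end{lemma}

\begin{proof}
\emph{Step 1. Two identities.} Let $G(v)=\int_v^\pi\sin^2s\,ds$ and
$$\UUU(t,r,v)=-\frac{\sin2b}{r}G(v)+\frac{\sin^2b}{r}\sin^2v,$$
so that $\partial_v\UUU=rF_1$. Denote by $\UUU_t$, $\UUU_r$ the partial derivatives at fixed $v$. The energy and virial identities are
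\begin{align}
\label{id1}
\frac{d}{dt}\Big(\frac12\dd^2-\int_0^t\UUU\,dr\Big)&=-\int_0^t\UUU_t\,dr,\\
\label{id2}
\frac{d}{dt}\int_0^tr\,v_tv_r\,r\,dr&=-\|v_t\|^2-\int_0^t(\UUU+r\UUU_r)\,dr.
\end{align}
Let $c_1=\int_0^\infty G(Q)dr>0$ and $\mm=4c_1a_0t^{\nu-1}\mu$. We have $|G(v)-G(Q_\mu)|\lesssim\theta^2|w|+|w|^3$ and $G(Q_\mu)\lesssim\jy^{-3}$. Thus by \eqref{dtnu} and \eqref{modul},
\begin{gather*}
\Big|\int_0^tG(v)dr-c_1\mu\Big|+\int_0^t\frac{r^2}{t^2}|G(v)|dr\lesssim t(\mu+\dd^2),\\
\|\sin v\|^2\lesssim\mu^2L+t^2\dd^2.
\end{gather*}
By \eqref{devb}, the integrals over $(0,t)$ of $\UUU$, $t\UUU_t$ and $r\UUU_r$ are therefore equal to $\mm$, $(\nu-1)\mm$ and $0$ respectively, up to errors $O\big(t(|\mm|+\dd^2)\big)$. Furthermore, since $rv_r=r\psi+\sin v$,
$$\Big|\int_0^tr\,v_tv_r\,r\,dr\Big|\lesssim t\dd^2+\frac{\mu^2L}{t}\lesssim t^{1/2}(|\mm|+\dd^2).$$
Let $J(t)=\int_0^t(|\mm|+\dd^2)ds$. Integrating \eqref{id1} and \eqref{id2} from $0$, we obtain
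\begin{align}
\label{int1}
\frac12\dd^2&=\mm-(\nu-1)\int_0^t\mm\frac{ds}{s}+O\big(t(|\mm|+\dd^2)+J\big),\\
\label{int2}
\int_0^t\mm\,ds&\lesssim t^{1/2}(|\mm|+\dd^2)+tJ.
\end{align}

\step{Step 2. The sign of $a_0$.} Assume $a_0<0$. Since $\mu(t)/t\to0$, there are arbitrarily small $t$ such that $\mu(s)/s\leq\mu(t)/t$ for all $s\leq t$. For such $t$ we have $|\mm(s)|\leq(s/t)^\nu|\mm(t)|$. Then \eqref{int1} gives first $\sup_{s\leq t}\dd(s)^2\lesssim|\mm(t)|$, and next
$$\tfrac12\dd(t)^2\leq-\tfrac1\nu|\mm(t)|+Ct|\mm(t)|<0,$$
which is absurd.

\step{Step 3. Conclusion.} Now $\mm>0$, and \eqref{int1} gives $\dd^2\lesssim\mm+J$. Integrating, we get $J\lesssim\int_0^t\mm\,ds$. By \eqref{int2}, $J\lesssim t^{1/2}(\mm+\dd^2)$, and thus $\dd^2\lesssim\mm$.
\end{proof}

\subsection{Proof of Proposition \ref{pr.scale}}
It remains to show that $\mu/\lambda\to1$.

\step{Step 1. Local decay.} Let $\dd_{\rm loc}=\|\theta^{1/2}(\phi,\psi)\|$. By \eqref{modul}, $|c-\sgn(1-y)|\lesssim\theta+\dd$. Take $q$ from Claim \ref{cl.weight} with $\gamma_0=0$, and apply \eqref{idV} with the weight $\mu^{-1}q(r/\mu)$. Using \eqref{weight} with $\gamma=0$,
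$$\frac{d}{dt}\int yq(y)\phi\psi\,r\,dr\leq\frac1\mu\Big(\delta\dd^2-\frac1\delta\dd_{\rm loc}^2\Big)+C_\delta\Big(\frac{|\mu'|}{\mu}\dd^2+\|F_1\|\dd\Big).$$
By Lemma \ref{lem.virial}, $\dd^2/\mu\lesssim t^{\nu-1}$. Integrating, we get $\int_0^t\dd_{\rm loc}^2/\mu\leq C\delta^2t^\nu+C_\delta t^{2\nu}$. Since $\delta$ is arbitrary, the Cauchy--Schwarz inequality yields
\begin{equation}
\label{localdecay}
\int_0^t\frac{\dd\,\dd_{\rm loc}}{\mu}\,ds=o(t^\nu).
\end{equation}

\step{Step 2. Equation of the scale.} Let
$$z=\int_0^t(\pi-v+\sin v)\,dr,\qquad p=-\int_0^t(1-\cos Q_\mu)\phi\,dr.$$
By \eqref{modul}, $z'=p+O(\dd^2)$ and $z=4\mu L+O(\mu+t\dd)$. Also $|p|\lesssim\dd\sqrt L$, which tends to $0$ by Lemma \ref{lem.virial}. By \eqref{Dirac} and an integration by parts,
\begin{multline*}
p'=-\int(1-\cos Q_\mu)(\cos v-\cos Q_\mu)\psi\,\frac{dr}{r}+\frac{\mu'}{\mu}\int\sin^2Q_\mu\,\phi\,dr\\
-\int(1-\cos Q_\mu)F_1\,dr.
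\end{multline*}
The first two terms are $O(\dd\,\dd_{\rm loc}/\mu)$. Since $\int_0^\infty(1-\cos Q)\sin^2Q\,\frac{dr}{r}=2$, the last one is $(8a_0+o(1))t^{\nu-1}$ by \eqref{devb} and \eqref{modul}. Integrating twice and using \eqref{localdecay},
$$z=\Big(\frac{8a_0}{\nu(\nu+1)}+o(1)\Big)t^{\nu+1}.$$
As $t\dd\lesssim(t^{\nu+1}\mu)^{1/2}$ and $L\to\infty$, we deduce $\mu L\sim\frac{2a_0}{\nu(\nu+1)}t^{\nu+1}$. Hence $L\sim\nu\ell$ and $\mu\sim\lambda$. \qed

\section{Estimates near an approximate solution}
\label{sec.constr}

From now on $a_0>0$, $y=r/\lambda(t)$ and $\theta=\theta(y)$. We let
$$\omega=\jy^{1/10},\qquad\eta=\frac{\log\ell}{\sqrt\ell},\qquad S=t\partial_t+r\partial_r,\qquad Z=S-1.$$
Since $r/t\leq(\lambda/t)^{1/10}\omega$ in the cone,
\begin{equation}
\label{room}
\ell^C\,r/t=o(\omega)\quad\text{for every constant }C.
\end{equation}

\subsection{A change of unknown}
Write $U=2\arccot(f/r)$, with values in $(0,2\pi)$. The bubble $Q_\mu$ corresponds to the constant $f=\mu$. With $\rho=\frac{1-\cos U}{r}=\frac{2r}{r^2+f^2}$,
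\begin{equation}
\label{Uf}
U_t=-\rho f_t,\qquad U_r-\frac{\sin U}{r}=-\rho f_r.
\end{equation}
Equation \eqref{WM} becomes $\PPP(f):=\Box_0f-\NNN(f,f_t,f_r)=0$, where $\Box_0=\partial_t^2-\partial_r^2+\frac1r\partial_r$ and
\begin{align}
\label{defN}
\NNN(f,f_t,f_r)&=\frac{2(1+\cos U)}{r}f_r+\frac{\sin U}{r}(f_t^2-f_r^2)\\
\notag
&=\frac{\lambda}{t^2}\Phi,\qquad \Phi=\frac{4A_0^2A_2+2A_0A_1^2-2A_0(r/t)^2A_2^2}{y^2+A_0^2}.
\end{align}
Here $A=(A_0,A_1,A_2)=\lambda^{-1}(f,\,tf_t,\,t^2f_r/r)$. If $|A|\lesssim\omega$ and $y^2+A_0^2\approx\jy^2$, then
\begin{equation}
\label{symbol}
\begin{gathered}
|\partial_A^\gamma\Phi|\lesssim\omega^{3-|\gamma|}\jy^{-2},\\
|\partial_A^\gamma\partial_{A_2}\Phi|\lesssim\min(1,y^2)\,\omega^{2-|\gamma|}\jy^{-2}\quad\text{if }|\gamma|\geq1.
\end{gathered}
\end{equation}
The second bound holds because $\partial_{A_2}\Phi-4$ contains a factor $y^2$. We measure functions with the pointwise quantity
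$$[h]_j=\frac1\lambda\sum_{i\leq j}\Big(|Z^ih|+t|\partial_tZ^ih|+\frac{t^2}{r}|\partial_rZ^ih|\Big).$$

\subsection{The approximate solution}
Let $T$ be the smooth even solution of
\begin{equation}
\label{defT}
T''+\frac{3-y^2}{y(1+y^2)}T'=\nu(\nu+1)-\frac{2(\nu+1)^2}{1+y^2},\qquad T(0)=0,
\end{equation}
and let
$$f_0=f^*+\chi\Big(\frac{4r}{t}\Big)\Big(\lambda+\frac{\lambda^3}{t^2}T(y)-r^2a(t)\Big).$$
The following lemma is proved in Appendix \ref{app.approx}.

\begin{lemma}
\label{lem.approx}
For $y\leq2$ we have $f_0=(1+o(1))\lambda$ and $t\partial_tf_0=(\nu+1+o(1))\lambda$. The error $\PPP(f_0)$ vanishes for $r\geq t/2$, and for every $j$,
$$[f_0]_j\lesssim\omega,\qquad|S^j\PPP(f_0)|\lesssim\frac{\lambda}{t^2}\Big(\frac1\ell+\frac rt\log\ell\Big).$$
\end{lemma}

\subsection{Uniform bounds}
Let $t_n\to0$, and let $f_n$ be the solution of
\begin{equation}
\label{eqfn}
\PPP(f_n)=\chi(t/t_n)\PPP(f_0),\qquad f_n=f_0\ \text{ for }t\leq t_n.
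\end{equation}
This is a radial semilinear wave equation on $\RR^{1+4}$, since
$$\PPP(f)=f_{tt}-f_{rr}-\frac3rf_r+\frac{4rf_r-2f(f_t^2-f_r^2)}{r^2+f^2}.$$
The solution is smooth, and equal to $f^*$ for $r\geq t$. It continues as long as it stays bounded in $C^1$ and $r^2+f_n^2$ stays bounded from below.

\begin{prop}
\label{pr.uniform}
There exist $T_0>0$ and $C>0$, independent of $n$, such that $f_n$ is defined up to the time $T_0$ and $[f_n-f_0]_4\leq C\eta\,\omega$.
\end{prop}

\begin{proof}
Write $f=f_n=f_0+h$ and $h_j=Z^jh$. By continuity, it suffices to prove the bound on an interval $[t_n,T_1]$, $T_1\leq T_0$, where
\begin{equation}
\label{boot}
[h]_4\leq\omega/2.
\end{equation}
Then \eqref{symbol} applies on the segment between $f_0$ and $f$. Moreover $m:=r\rho^2$ satisfies $m\,dr\approx y^3\jy^{-4}dy$ and $|Sm|\lesssim m$. Let
$$\EEE=\sum_{j\leq8}\big(\|\rho\,\partial_th_j\|+\|\rho\,\partial_rh_j\|\big),\qquad H_j=\sum_{i\leq j}\big(|h_i|+r|\partial_rh_i|\big),\qquad \ee=\frac{\lambda}{t^2}\log\ell.$$
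We will often use
\begin{equation}
\label{dtH}
t|\partial_th_j|\lesssim H_{j+1},\qquad|h_j(t,r)-h_j(t,r')|\lesssim\EEE\Big(r'+\frac{\lambda}{y}\Big)\quad(r\leq r').
\end{equation}
The second bound, valid for $j\leq8$, is the Cauchy--Schwarz inequality. Taking $r'=t$ gives $|h_j|\lesssim t\EEE(1+1/y)$.

\step{Step 1. The commuted equations.} Let
$$\LLL h=\frac1m\big((mh_t)_t-(mh_r)_r\big).$$
This is the linearization of $\PPP$ at $f$, without its term of order zero. We claim that for $j\leq8$, $\LLL h_j=R_j+e_j$, where $e_j=(S+1)^j\big[(\chi(t/t_n)-1)\PPP(f_0)\big]$ and
\begin{equation}
\label{boundR}
|R_j|\lesssim\frac{\omega^2}{\jy^2}\Big(\frac{H_{\max(j,1)}}{t^2}+\min(1,y^2)\sum_{i<j}\frac{|\partial_rh_i|}{r}\Big).
\end{equation}
Indeed, $Z$ generates the scaling $f\mapsto e^{-s}f(e^st,e^sr)$, under which $\PPP$ is covariant. Hence for $j\geq1$, $(S+1)^j\PPP(f)$ equals $\Box_0Z^jf-\NNN'(f)Z^jf$, plus a linear combination of terms
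$$\NNN^{(k)}(f)[Z^{j_1}f,\dots,Z^{j_k}f],\qquad k\geq2,\quad j_i\geq1,\quad j_1+\dots+j_k=j.$$
Subtract the same expression for $f_0$. Apart from $\LLL h_j$ and $\partial_f\NNN\,h_j$, we obtain terms containing a derivative of $\Phi$ of order at least two and a factor $h_i$ with $i<j$. At most one index in a product exceeds $4$. By \eqref{boot} and Lemma \ref{lem.approx}, we can thus keep one factor $h_i$ and bound all the others by $\omega$. Now \eqref{boundR} follows from \eqref{symbol} and \eqref{dtH}. For $j=0$ we use Taylor's formula instead, noting that $\partial_{A_2}^2\Phi$ contains the factor $(r/t)^2$.

By Lemma \ref{lem.approx} and \eqref{room}, $e_j$ vanishes for $r\geq t/2$, and
\begin{equation}
\label{bounde}
\|\rho e_j\|\lesssim\ee,\qquad|e_j|\lesssim\eta\omega\lambda/t^2.
\end{equation}

\step{Step 2. An elliptic estimate.} Replacing $t\partial_t$ by $S-r\partial_r$ in the definition of $\LLL$, we find
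$$\partial_r\Big[m\Big(\Big(1-\frac{r^2}{t^2}\Big)\partial_rh_j+\frac{r}{t^2}Sh_j\Big)\Big]=\frac1t\big((Sm)\partial_th_j+m\,\partial_tSh_j\big)-m\LLL h_j.$$
Let $\AAA g=\frac{\jy^4}{y^4}\int_0^y|g|\frac{z^3dz}{\langle z\rangle^4}$, where $g$ is evaluated at $r=\lambda z$. Integrating from the axis gives, for $r\leq t/2$ and $j\leq7$,
\begin{equation}
\label{elliptic}
\frac{|\partial_rh_j|}{r}\lesssim\frac{|h_j|+|h_{j+1}|}{t^2}+\AAA\Big(\frac{|\partial_th_j|+|\partial_th_{j+1}|}{t}+|R_j|+|e_j|\Big).
\end{equation}
The operator $\AAA$ maps $\omega$ to $O(\omega)$ and $\omega(1+1/y)$ to $O(\omega(1+1/y))$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{boundA}
\AAA g\lesssim(1+y^{-2})\min(\omega,\sqrt\ell)\,\|\rho g\|.
\end{equation}

Let us show by induction on $j\leq8$ that
\begin{equation}
\label{Rloc}
\|\theta^{-1/2}\rho R_j\|\lesssim\EEE/t+\ee.
\end{equation}
If this holds for all $i<j$, then \eqref{elliptic} and \eqref{boundA} give, for these $i$,
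$$\min(1,y^2)|\partial_rh_i|/r\lesssim\omega(\EEE/t+\ee),\qquad r\leq t/2.$$
Together with the bound $|h_i|\lesssim t\EEE(1+1/y)$, this controls the corresponding terms of \eqref{boundR}, because
$$\int_0^\infty\theta^{-1}\omega^6\jy^{-4}(1+y^{-2})\frac{y^3dy}{\jy^4}<\infty.$$
The terms $r|\partial_rh_i|/t^2$, and the terms $|\partial_rh_i|/r$ for $r\geq t/2$, are controlled directly by $\EEE/t$. This proves \eqref{Rloc}.

\step{Step 3. Energy bound.} The pair $(\rho\,\partial_th_j,\rho\,\partial_rh_j)$ solves \eqref{Dirac} with
$$c=\cos U-f_r\sin U,\qquad\beta=\frac{2ff_t}{r^2+f^2},\qquad F=\big(\rho(R_j+e_j),0\big).$$
Let $\alpha(t)=\beta(t,0)$. By \eqref{boot} and Lemma \ref{lem.approx}, $t\alpha\approx1$, $|\alpha'|\lesssim t^{-2}$ and $|f_r|\lesssim\lambda\omega/t=o(1)$. For $y\leq1$, the functions $f$ and $tf_t=Sf-rf_r$ differ from their values at $r=0$ by $O(\lambda r^2/t^2)$, so $t|\beta-\alpha|\lesssim y^2$. For $y\geq1$ we have $t|\beta|\lesssim\omega^2y^{-2}$. Thus \eqref{hyp.coef} holds uniformly in $n$.

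Apply Proposition \ref{pr.energy} with $F^\flat=(\rho R_j,0)$, and sum over $j\leq 8$. By \eqref{bounde} and \eqref{Rloc}, the sum $\FFF\approx\EEE^2$ satisfies
$$\FFF'\leq C\delta\,\FFF/t+C_\delta\,t\ee^2,$$
where $C$ is independent of $\delta$. Fix $\delta$ with $C\delta\leq1/2$. Since $\FFF(t_n)=0$,
\begin{equation}
\label{boundE}
\EEE\lesssim t\ee=\frac\lambda t\log\ell.
\end{equation}

\step{Step 4. Pointwise bounds for $r\leq t/2$.} Let $j\leq8$. For $\lambda(t)\leq r\leq t$, write $h_j(t,r)=\int_r^t\partial_th_j(s,r)ds$, and note that $m(s,r)\approx1/r$ there. By Minkowski's inequality and \eqref{boundE},
$$\Big(\int_\lambda^th_j^2\,\frac{dr}{r}\Big)^{1/2}\lesssim\int_{t_n}^t\EEE\,ds\lesssim\lambda\log\ell.$$
Hence $|h_j|\lesssim\eta\lambda$ at some point of $[\lambda,\sqrt{\lambda t}]$. By \eqref{dtH}, \eqref{boundE} and \eqref{room},
\begin{equation}
\label{point1}
|h_j|\lesssim\eta\lambda\omega(1+1/y),\qquad r\leq t,\quad j\leq8.
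\end{equation}
By \eqref{boundA}, \eqref{boundE} and \eqref{room}, $\AAA(r\partial_rh_j)$ obeys the same bound, and thus so does $\AAA H_8$. Using \eqref{dtH}, \eqref{boundR} and \eqref{bounde} in \eqref{elliptic}, an induction on $j$ gives
$$t^2|\partial_rh_j|/r\lesssim\eta\lambda\omega(1+1/y),\qquad r\leq t/2,\quad j\leq6.$$
Integrating inward from $y=1$, we remove the factor $1+1/y$ from \eqref{point1} for $j\leq6$. Thus $H_6\lesssim\eta\lambda\omega$ for $r\leq t/2$. The same induction now gives $t^2|\partial_rh_j|/r\lesssim\eta\lambda\omega$ for $j\leq4$. With \eqref{dtH}, this proves $[h]_4\lesssim\eta\omega$ for $r\leq t/2$.

\step{Step 5. Pointwise bounds for $r\geq t/2$.} Let $j\leq4$. In this region, \eqref{boot} and Step 1 give $|\Box_0h_j|\lesssim\omega^3y^{-2}\lambda/t^2\lesssim\eta\omega\lambda/t^2$. Let $\zeta=(\partial_t-\partial_r)h_j$. Then $(t+r)\partial_rh_j=Sh_j-t\zeta$, and by \eqref{point1},
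$$(\partial_t+\partial_r)\zeta=\frac{t}{r(t+r)}\zeta+O\Big(\frac{\eta\omega\lambda}{t^2}\Big).$$
Integrate along the outgoing ray, starting from its intersection with $\{r=t/2\}$, where Step 4 applies. The homogeneous solution is $r(t+r)^{-1/2}\approx t^{1/2}$. On the other hand, $\eta\omega\lambda/t\approx\eta(\lambda/t)^{9/10}$ is $t^{9\nu/10}$ up to logarithms, and $9\nu/10>1/2$. Hence $|\zeta|\lesssim\eta\omega\lambda/t$. The same bound follows for $\partial_rh_j$ and $\partial_th_j$, which completes the proof.
\end{proof}

\section{Proof of main results}
\label{sec.proofs}

\subsection{Existence of the special solution}
\begin{proof}[Proof of Theorem \ref{th.exist}]
By Proposition \ref{pr.uniform}, a subsequence of $(f_n)$ converges locally uniformly in $\{t>0\}$. Its limit $f$ is locally Lipschitz, equal to $f^*$ for $r\geq t$, and satisfies
\begin{equation}
\label{boundf}
[f-f_0]_4\lesssim\eta\omega,\qquad[f]_4\lesssim\omega.
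\end{equation}
Let $U=2\arccot(f/r)$ in the cone and $U=u^*$ outside. The functions $2\arccot(f_n/r)$ solve \eqref{WM} for $t\geq2t_n$, so $U$ solves \eqref{WM} in the sense of distributions. Near the axis $U/r$ is bounded, locally in time, so $U$ is a solution in the sense of \S\ref{sub.cauchy}. By the chain rule, $\PPP(f)=0$ for $r>0$. By \eqref{Uf} and \eqref{boundf},
$$\|U_t\|+\Big\|U_r-\frac{\sin U}{r}\Big\|\lesssim(\lambda/t)^{9/10},$$
so \eqref{Bogo} gives $E(U(t);t)\to4\pi$. Finally $\partial_rU(t,0)=2/f(t,0)$, and $f(t,0)=\lambda(1+O(\eta))$.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{th.unique}]
Let $u$ be a one-bubble solution with radiation $u^*$. By Proposition \ref{pr.scale}, $a_0>0$. Let $U$ and $f$ be as above. In this proof
$$\rho=\frac{1-\cos u}{r},\qquad g=r\cot\frac u2,\qquad h=g-f.$$
By Proposition \ref{pr.scale}, $|u-Q_\mu|\lesssim t^\nu$ in the cone, with $\mu\sim\lambda$. Using also \eqref{room},
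\begin{equation}
\label{boundg}
\rho\approx\frac1r\ \text{ and }\ |g|\lesssim\lambda\omega\quad\text{if }y\geq1,\qquad g=(1+o(1))\lambda\quad\text{if }1\leq y\leq2.
\end{equation}
Near the axis $u$ may vanish, and we have no bound on $g$. For this reason we only use expressions that are smooth functions of $u$.

\step{Step 1. The relative fields.} Let
$$\sigma(t)=\int_1^2h(t,\lambda y)dy,\qquad\alpha(t)=\frac{f_t(t,0)}{f(t,0)+\sigma(t)},\qquad\ta=\alpha\chi(y).$$
By \eqref{boundf} and \eqref{boundg}, $\sigma=o(\lambda)$ and $t\alpha\approx1$. Let $k=\sin u-\rho(f+\sigma)$, which equals $\rho(h-\sigma)$. Define $\Psi=(\phi,\psi)$ by
\begin{align*}
\phi&=u_t-X,& X&=-\rho f_t-\ta k,\\
\psi&=u_r-Y,& Y&=\frac{\sin u}{r}-\rho f_r.
\end{align*}
Wherever $g$ is defined,
\begin{equation}
\label{Psih}
\phi=-\rho\big(h_t-\ta(h-\sigma)\big),\qquad\psi=-\rho h_r.
\end{equation}
In particular $\Psi=0$ for $r>t$. Let $N(t)=\|\Psi\|$. We have $\|\rho\mathbf{1}_{y\leq2}\|\lesssim1$ and $\|k\mathbf{1}_{y\leq 2}\|\lesssim\lambda$. Thus Proposition \ref{pr.scale}, \eqref{boundf} and \eqref{boundg} give
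\begin{equation}
\label{Nsmall}
N\lesssim t^\nu+(\lambda/t)^{9/10}\lesssim t^{1/2}.
\end{equation}
Since $h(t,t)=0$, \eqref{Psih} and the Cauchy--Schwarz inequality give
\begin{equation}
\label{boundh}
|h|\lesssim tN\quad(y\geq1),\qquad|h-\sigma|\lesssim\lambda N\quad(1\leq y\leq2).
\end{equation}
It follows that $|\sigma|\lesssim tN$ and, by \eqref{Psih}, that $|\sigma'|\lesssim N$. Consequently
\begin{equation}
\label{alphaprime}
t\lambda|\alpha'|\lesssim\lambda/t+N\longrightarrow0.
\end{equation}

Let $U_\sigma=2\arccot\frac{f+\sigma}{r}$. It solves $\partial_rU_\sigma=Y(U_\sigma)$, so $w=u-U_\sigma$ satisfies $w_r=\gamma w/r+\psi$, where $\gamma$ is an average of $rY_u=\cos u-f_r\sin u$ between $u$ and $U_\sigma$. The function $\gamma$ is bounded, and $\gamma\geq1/2$ for $y\leq1/4$. Moreover $|w(t,\lambda)|\lesssim N$ by \eqref{boundh}. Solving the equation from $r=\lambda$, and using Young's inequality in the variable $\log r$, we get
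\begin{equation}
\label{Hardy}
\Big\|\frac{u-U_\sigma}{r}\mathbf{1}_{y\leq2}\Big\|\lesssim N.
\end{equation}

\step{Step 2. The relative system.} Consider $X$ and $Y$ as functions of $(t,r,u)$. By \eqref{WM} and the chain rule, $\Psi$ solves \eqref{Dirac} with $c=rY_u$, $\beta=-X_u$ and
\begin{align*}
F_1&=Y_r+YY_u+\frac Yr-X_t-XX_u-\frac{\sin2u}{2r^2},\\
F_2&=X_r+YX_u-Y_t-XY_u.
\end{align*}
Second derivatives of $f$ enter only through $f_{tr}-f_{rt}=0$ and through $f_{tt}-f_{rr}$, which is locally bounded for $r>0$. The computation is thus valid in distributions, including across the cone. The condition at the axis follows from \eqref{axis}.

The sources are trigonometric polynomials in $u$, and they can be computed in the coordinate $g$. There $X=-\rho\xi$ with $\xi=f_t+\ta(g-f-\sigma)$, and
$$F_1=\rho\Big(\xi_t+\xi\xi_g-f_{rr}+\frac{f_r}{r}-\NNN(g,\xi,f_r)\Big),\qquad F_2=-\rho\big(\xi_r+f_r\xi_g-f_{rt}\big).$$
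Using $\PPP(f)=0$, we obtain
\begin{equation}
\label{sources}
\begin{aligned}
F_1&=(\ta_t+\ta^2)k-\ta\sigma'\rho-\rho\big(\NNN(g,\xi,f_r)-\NNN(f,f_t,f_r)\big),\\
F_2&=-\ta_rk.
\end{aligned}
\end{equation}

Let $\xi_0=f_t-\ta(f+\sigma)$, so that $\xi=\ta g+\xi_0$. By the choice of $\alpha$, $\xi_0(t,0)=0$. Writing $tf_t=Sf-rf_r$ and using \eqref{boundf},
\begin{equation}
\label{xi0}
|\xi_0|\lesssim\lambda r^2/t^3\quad(y\leq1),\qquad|\xi_0|\lesssim\lambda\omega/t\quad(y\geq1).
\end{equation}
The coefficients of the system are
$$c=\cos u-f_r\sin u,\qquad\beta=\ta\cos u+\frac{\sin u}{r}\xi_0.$$
They satisfy \eqref{hyp.coef}, by Proposition \ref{pr.scale}, \eqref{boundg}, \eqref{alphaprime} and \eqref{xi0}.

\step{Step 3. Estimates of the sources.} We show that $F=F^\flat+F^\sharp$, with
\begin{equation}
\label{split}
\|\theta^{-1/2}F^\flat\|\lesssim N/t,\qquad\|F^\sharp\|=o(N/t).
\end{equation}
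The term $F_2$ is supported in $1\leq y\leq2$, and it is $O(N/(t\lambda))$ by \eqref{boundh}. We put it in $F^\flat$.

For $y\geq2$ we have $\ta=0$. By \eqref{symbol}, \eqref{boundg} and \eqref{boundh},
$$|F_1|\lesssim\frac1r\,\frac{\omega^2}{y^2}\,\frac{|h|}{t^2}\lesssim\frac1r\,\frac{\omega^2}{y^2}\,\frac Nt,$$
and we put this term in $F^\flat$ as well.

For $y\leq2$, consider $F_1$ as a function of $u$, and write $F_1(u)=F_1(U_\sigma)+(F_1(u)-F_1(U_\sigma))$. At $u=U_\sigma$ we have $k=0$, $\xi=f_t$ and $\rho\lesssim y/\lambda$. By \eqref{sources} and \eqref{symbol},
$$|F_1(U_\sigma)|\lesssim\frac y\lambda\Big(\frac{|\sigma'|}{t}+\frac{|\sigma|}{t^2}\Big)\lesssim\frac y\lambda\,\frac Nt,$$
which again goes into $F^\flat$. To bound the difference, we use the identity
$$\rho\,\frac{\sin u}{r}\,\xi^2=\sin u\Big(\ta^2(1+\cos u)+2\ta\frac{\xi_0}{r}\sin u+\frac{\xi_0^2}{r^2}(1-\cos u)\Big).$$
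By \eqref{xi0}, its derivative in $u$ is $O(t^{-2})$. For the other terms of \eqref{sources}, we use that $f_r/r$ and $\NNN(f,f_t,f_r)$ are $O(\lambda/t^2)$, that $|\rho_u|\leq1/r$ and that $|k_u|\lesssim\lambda/r$. Altogether, uniformly in $u\in\RR$,
$$|\partial_uF_1|\lesssim\frac1r\Big(\lambda|\alpha'|+\frac{\lambda}{t^2}+\frac Nt\Big)=o\Big(\frac{1}{tr}\Big).$$
By \eqref{Hardy}, $F^\sharp=\big((F_1(u)-F_1(U_\sigma))\mathbf{1}_{y\leq2},0\big)$ satisfies \eqref{split}.

\step{Step 4. End of the proof.} By Proposition \ref{pr.energy} and \eqref{split}, $\FFF'\leq C\delta\,\FFF/t$ for small $t$, with $C$ independent of $\delta$. Choose $\delta$ such that $C\delta\leq1/2$. Then $t^{-1/2}\FFF(t)$ is nonincreasing. By \eqref{Nsmall} it tends to $0$ as $t\to0$, so it vanishes. Thus $N=0$ for small $t$. By \eqref{boundh}, $h=0$ for $y\geq1$ and $\sigma=0$. By \eqref{Hardy}, $u=U$ for $y\leq2$ as well.
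\end{proof}

\subsection{The threshold case}
\begin{proof}[Proof of Theorem \ref{th.classif}]
Assume that $u$ does not scatter in one of the time directions. We use the main theorem of \cite{Rod}. It states that $u$ then blows up in finite time in that direction and scatters in the other one, and that at the blow-up time it converges to a superposition of two harmonic maps, the outer one having a finite positive limiting scale. After a change of sign, a time reversal, a time translation and a scaling, $u$ is therefore defined on $(0,\infty)$, and for some function $\mu(t)\to0$,
$$\lim_{t\to0}\big\|\big(u(t)-Q_{\mu(t)}+Q,\;u_t(t)\big)\big\|_\HHH=0.$$
On $\{r\geq r_1\}$, for any $r_1>0$, the data of $u$ converge to those of the stationary solution $\pi-Q$. Away from the axis, \eqref{WM} has a Lipschitz nonlinearity. Continuous dependence and finite speed of propagation thus give $u=\pi-Q$ for $r\geq t$. It follows that
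$$E(u(t);t)=8\pi-\big(4\pi-E(Q;t)\big)\longrightarrow4\pi.$$
Hence $u$ is a one-bubble solution with radiation $\pi-Q$. By Theorem \ref{th.unique} and uniqueness in the Cauchy problem, $u=U_{\min}$.
\end{proof}

\appendix

\section{Construction of the weight}
\label{app.weight}
We prove Claim \ref{cl.weight}. Let $q_0=\gamma_0/2+\delta/4$, and choose $y_0>0$ with $(K+1/\delta)y_0\leq\delta/4$. Note that $\theta\leq\min(y,1/y)$. For a large integer $n$, let
$$q(y)=\begin{cases}q_0,&y\leq y_0,\\ q_0(y/y_0)^n,&y_0\leq y\leq1/y_0,\\ \big(q(1/y_0)-\frac\delta2\log(y_0y)\big)_+,&y\geq1/y_0.\end{cases}$$
Denote by $W$ the left-hand side of \eqref{weight}, and assume $\eps_0\leq\delta/4$.

If $y<y_0$, then
$$W\leq\max(\gamma_0-2q_0,\,q_0-\gamma_0)+K\theta+\eps_0\leq\delta/2+K\theta\leq\delta-\theta/\delta.$$
If $y_0<y<1/y_0$, then $W\leq K+2+(2-n/2)q$. As $q\geq q_0$, this is at most $-1/\delta$ for large $n$. Fix such an $n$.

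If $y>1/y_0$, then $-1-\eps_0\leq c\leq0$ and $|\gamma|\leq K\theta+\eps_0$. Hence
$$W\leq\delta/4+K\theta+\eps_0(1+\max q),$$
which is at most $\delta-\theta/\delta$ when $\eps_0$ is small enough. \qed

\section{Estimates on the approximate solution}
\label{app.approx}
We prove Lemma \ref{lem.approx}. All the bounds below remain true after applying $t\partial_t$ and $r\partial_r$ any number of times. By \eqref{defT},
$$T'(y)=\frac{(1+y^2)^2}{y^3}\int_0^y\frac{z^3}{(1+z^2)^2}\Big(\nu(\nu+1)-\frac{2(\nu+1)^2}{1+z^2}\Big)dz,$$
so that $y^{-2}T=\frac{\nu(\nu+1)}{2}\log\jy+O(1)$. By \eqref{defa} and \eqref{deflambda},
$$\frac{t^2a}{\lambda}=\frac{\nu(\nu+1)}{2}\,\nu\ell+O(1),\qquad\log\frac t\lambda=\nu\ell+\log\ell+O(1).$$
The leading terms cancel in $D=y^{-2}T-t^2a/\lambda$; this is what fixes the constant in \eqref{deflambda}. We get
$$f_0=f^*+\chi\Big(\frac{4r}{t}\Big)\lambda\Big(1+\frac{r^2}{t^2}D\Big),\qquad|D|\lesssim\log\ell+\Big|\log\frac{t}{r+\lambda}\Big|.$$
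By \eqref{devb}, $\Box_0f^*=\NNN(f^*,f^*_t,f^*_r)=O(t^{3\nu-1})$, which is $O(\lambda/(t^2\ell))$.

For $r\leq t/4$, we have $f_0=\lambda+\lambda^3t^{-2}T+O(r^4t^{\nu-3})$. The corresponding vector $A$ is
$$A=\Big(1,\;\nu+1+\frac1\ell,\;\frac{T'}{y}\Big)+O\Big(\ell\,\frac{r^2}{t^2}\Big).$$
Since $\jy^{-2}r^2/t^2\leq\lambda^2/t^2$, \eqref{defN} gives
$$\frac{t^2}{\lambda}\NNN(f_0,\partial_tf_0,\partial_rf_0)=\frac{4T'/y+2(\nu+1)^2}{1+y^2}+O\Big(\frac1\ell\Big).$$
The operator $\partial_r^2-\frac1r\partial_r$ annihilates $r^2a(t)$, and $t^2\lambda''/\lambda=\nu(\nu+1)+O(1/\ell)$. Therefore
$$\frac{t^2}{\lambda}\Box_0f_0=\nu(\nu+1)-T''+\frac{T'}{y}+O\Big(\frac1\ell+\frac rt\log\ell\Big).$$
The main terms of these two expressions coincide by \eqref{defT}.

For $r\geq t/4$ we have $A=O(\ell)$, so the nonlinear term is $O(\ell^3y^{-2}\lambda/t^2)$. In this region $D=O(\log\ell)$, and thus $\Box_0f_0=O(\lambda t^{-2}\log\ell)$. For $r\geq t/2$, $f_0=f^*$ is an exact solution. This proves the bound on $\PPP(f_0)$. The bounds on $f_0$ follow from the expressions of $A$ and \eqref{room}. \qed

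\end{document}
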